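\documentclass{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Spin}{{\rm Spin}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\sd}{{\rm sd}}
\newcommand{\dlog}{{\rm dlog}\,}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\cA}{{\mathcal A}}

\begin{document}

\title[The Splitting Degree of Spin Torsors]{The Splitting Degree of Spin
Torsors in Dimensions 19 and 20}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the smallest $n$ for which a torsor under the split group $\Spin_n$
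need not have a splitting field of degree dividing the torsion index. In
characteristic zero it is $n=19$. For $\Spin_{19}$ and $\Spin_{20}$ the torsion
index is $16$, and we show that the optimal bound on the least degree of a
splitting field is $32$. For the $r$-th power of either group the two numbers
are $16^r$ and $32^r$.
\end{abstract}

\maketitle

\section{Introduction}

The splitting degree of a torsor measures how far the ground field has to be
enlarged before the torsor becomes trivial. Let $G$ be a linear algebraic group
and let $T$ be a $G$-torsor over a field $K$. A finite extension $L/K$ is a
\emph{splitting field} of $T$ if $T(L)\ne\emptyset$. The \emph{splitting
degree} and the \emph{index} of $T$ are
$$
\sd(T)=\min_L\,[L:K],\qquad \ind(T)=\gcd_L\,[L:K],
$$
where $L$ runs through the splitting fields of $T$.

For a split semisimple group the index is well understood. Grothendieck
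\cite{Gr58} proved that it divides the \emph{torsion index} $t(G)$, an integer
defined from the cohomology of the flag variety of $G$. His theorem produces a
zero-cycle of degree $t(G)$ on $T$, but it does not produce a single field of
that degree.

Totaro \cite{To04} asked whether a torsor under a connected group that has a
zero-cycle of degree $d$ must have a closed point of degree dividing $d$. For
$d=1$ this is an older question of Serre. Positive answers for several groups
were given by Garibaldi and Hoffmann \cite{GH06} and by Black and Parimala
\cite{BP14}. Gordon-Sarney and Suresh \cite{GS18} gave a negative answer for
certain non-split groups. For split groups and $d=t(G)$ the question reads as
follows.
\begin{quote}
$(*)$ Does every $G$-torsor have a splitting field of degree dividing $t(G)$?
\end{quote}
The answer is yes for ${\rm PGL}_n$ and $\SO_n$, and by the main theorem of
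\cite{To04} it is yes for $E_8$.

We consider the split groups $\Spin_n$, over a base field $k$ of characteristic
zero. Splitting a $\Spin_n$-torsor amounts to making a quadratic form in $I^3$
hyperbolic, where $I$ is the fundamental ideal of the Witt ring. The torsion
index of $\Spin_n$ was computed by Totaro \cite{To05}. For $n\le18$ it equals
the bound obtained from successive quadratic extensions and Pfister's
description of forms of dimension $12$. For $n=19$ and $n=20$ that procedure
gives $32$, whereas the torsion index is $16$. Our aim is to decide $(*)$ in
this first case.

For the lower bound we use a valuation with residue characteristic two. A
diagonal form in $I^3$ reduces to a symmetric bilinear form, and Kato
\cite{Ka82} attaches a differential $3$-form to the reduction. A splitting
field of small degree gives a large subspace on which this $3$-form vanishes.
The passage from characteristic zero to bilinear forms in characteristic two
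was used by Chapman and Tignol \cite{CT19} in a problem on linkage. Parimala and
Suresh \cite{PS14} used differential $2$-forms on the residue field to bound
the index of a Brauer class from below.

We then construct a form in $I^3$ of dimension $2m+2$ whose $3$-form
specializes to every trivector in $m$ variables (Corollary \ref{c:realize}).
This is the main step, and it reduces the problem to linear algebra.

The last ingredient is special to $m=9$. Any five points of the affine plane
over $\FF_3$ include a line. It follows that, for a suitable trivector, a
$5$-dimensional isotropic subspace can only be defined over an extension of
degree divisible by $3$. So the obstruction comes from the prime $3$, which is
not a torsion prime of $\Spin_n$.

Our results are the following.

\begin{theorem}\label{t:main}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item[(i)] If $3\le n\le18$, then every $\Spin_n$-torsor over an extension of
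$k$ has a splitting field of degree dividing $t(\Spin_n)$.
\item[(ii)] Let $n=19$ or $20$, so that $t(\Spin_n)=16$. Every $\Spin_n$-torsor
over an extension of $k$ has a splitting field of degree dividing $32$. There
is a $\Spin_n$-torsor $T$ over a rational function field over $k(\sqrt{-1})$
with
$$
\ind(T)=16,\qquad \sd(T)=32.
$$
\end{enumerate}
\end{theorem}

In particular, $32$ is the least integer $s$ such that every $20$-dimensional
form in $I^3$, over every field containing $\mathbb C$, becomes hyperbolic over
an extension of degree at most $s$.

Taking powers of the group gives the following.

\begin{theorem}\label{t:powers}
Let $G=(\Spin_n)^r$ with $n=19$ or $20$ and $r\ge1$. Every $G$-torsor over an
extension of $k$ has index dividing $16^r$ and splitting degree at most $32^r$.
There is a $G$-torsor with index $16^r$ and splitting degree $32^r$.
\end{theorem}

Both theorems follow from Proposition \ref{p:upper} and Theorem \ref{t:lower}.
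We do not decide $(*)$ for $n\ge21$, and the method does not apply in odd
characteristic.

\section{The Torsion Index}

In this section we collect the known facts on spin torsors that we need. All
fields here have characteristic zero.

\begin{theorem}\label{t:torsion}
The index of a $\Spin_n$-torsor divides $t(\Spin_n)$. For $3\le n\le20$ the
torsion index is as follows:
$$
\begin{array}{c|ccccc}
n & 3,\dots,6 & 7,\dots,12 & 13,14 & 15,16 & 17,\dots,20\\ \hline
t(\Spin_n) & 1 & 2 & 4 & 8 & 16
\end{array}
$$
\end{theorem}

\begin{proof}
The first statement is due to Grothendieck \cite{Gr58}; see also
\cite[\S1]{To05}. The values are given by \cite[Theorem 0.1]{To05}.
\end{proof}

\begin{lemma}\label{l:forms}
Let $n=2l+1$ or $2l+2$, with $l\ge1$. A $\Spin_n$-torsor $T$ over $K$ determines
a form $q_T\in I^3(K)$ of dimension $2l+2$, such that an extension of $K$ splits
$T$ if and only if it makes $q_T$ hyperbolic. Every form in $I^3(K)$ of
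dimension $2l+2$ that represents $-1$ arises in this way.
\end{lemma}

\begin{proof}
This is standard; see \cite[\S\S29, 31]{KMRT}. Let $h$ be the sum of $n/2$
hyperbolic planes if $n$ is even, and the sum of $l$ hyperbolic planes and
$\langle1\rangle$ if $n$ is odd. The image of
$H^1(K,\Spin_n)\to H^1(K,\SO_n)$ consists of the forms $q'$ of dimension $n$
with the same discriminant and Clifford invariant as $h$. The kernel of this map
is trivial over every field, because the spinor norm of $h$ is surjective. Put
$q_T=q'$ for $n$ even and $q_T=q'\perp\langle-1\rangle$ for $n$ odd. By
Merkurjev's theorem, $I^3$ consists of the even dimensional forms with trivial
discriminant and Clifford invariant. The lemma follows.
\end{proof}

\begin{proposition}\label{p:upper}
Let $q\in I^3(K)$ have dimension $2l+2$. If $l\le2$, then $q$ is hyperbolic.
Otherwise $q$ becomes hyperbolic over an extension of degree dividing
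$2^{\max(1,\,l-4)}$.
\end{proposition}

\begin{proof}
By Pfister \cite[Satz 14]{Pf66}, a nonzero anisotropic form in $I^3$ of
dimension at most $12$ has dimension $8$ or $12$ and is divisible by a binary
form. It therefore becomes hyperbolic over a quadratic extension. This settles
$l\le5$. If $l>5$, split off a hyperbolic plane over an extension of degree at
most $2$ and use induction.
\end{proof}

\section{Reduction Modulo Two}

For a field $F$ of any characteristic, $W(F)$ denotes the Witt ring of
nondegenerate symmetric bilinear forms, and $I(F)$ its fundamental ideal. In
characteristic zero we identify quadratic forms with symmetric bilinear forms.
We write
$$
[a]=\langle1,a\rangle\in I(F),\qquad a\in F^\times .
$$
Let $\Omega_F$ be the space of absolute K\"ahler differentials, let
$\Omega^3_F=\wedge^3\Omega_F$, and put $\dlog a=da/a$.

\begin{theorem}\label{t:kato}
Let $F$ have characteristic two. There is a homomorphism
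$\delta:I^3(F)\to\Omega_F^3$ which vanishes on $I^4(F)$ and satisfies
$$
\delta([a][b][c])=\dlog a\wedge\dlog b\wedge\dlog c .
$$
\end{theorem}

\begin{proof}
This is part of the main theorem of \cite{Ka82}.
\end{proof}

The formula shows that $\delta$ commutes with field extensions.

Valuations below are Krull valuations of any rank. We use two standard facts,
for which see \cite{EP05}.
\begin{enumerate}
\item[(V1)] For a finite extension of a henselian field, the ramification index
and the residue degree both divide the degree (Ostrowski's lemma).
\item[(V2)] If $L/K$ is finite and separable and $v$ is a valuation of $K$, then
$[L:K]$ is the sum of the degrees of the henselizations of $L$ over that of $K$,
taken over the extensions of $v$ to $L$.
\end{enumerate}

\begin{lemma}\label{l:reduce}
Let $\mathcal O$ be a valuation ring with fraction field $L$ of characteristic
zero and residue field $\lambda$. Let $a_1,\dots,a_{2l}\in\mathcal O^\times$. If
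$\langle a_1,\dots,a_{2l}\rangle$ is hyperbolic over $L$, then
$\langle\bar a_1,\dots,\bar a_{2l}\rangle=0$ in $W(\lambda)$.
\end{lemma}

\begin{proof}
Let $M\subset L^{2l}$ be a subspace of dimension $l$ on which the bilinear form
vanishes. The module $\mathcal O^{2l}/(M\cap\mathcal O^{2l})$ is finitely
generated and torsion free, hence free. So $M\cap\mathcal O^{2l}$ is a direct
summand of rank $l$. Its reduction is a subspace of half the dimension on which
the reduced form vanishes. Thus the reduced form is metabolic.
\end{proof}

\begin{lemma}\label{l:kernel}
Let $\lambda/\kappa$ be a finite extension in characteristic two, of inseparable
degree $2^j$. The kernel of $\Omega_\kappa\otimes_\kappa\lambda\to\Omega_\lambda$
has dimension at most $j$ over $\lambda$.
\end{lemma}

\begin{proof}
The extension is a separable extension followed by $j$ extensions of the form
$F(\sqrt a)/F$. For the separable step the map on differentials is an
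isomorphism. For each of the other steps its kernel is spanned by $da$.
\end{proof}

We also need to specialize zero-cycles.

\begin{lemma}\label{l:special}
Let $Y\to\mathbb A^N_{k_0}$ be a projective morphism, where $k_0$ is a field.
Suppose that its generic fiber has a point over an extension of degree $d$ of
the function field of $\mathbb A^N_{k_0}$. Then for every field $E\supseteq k_0$
and every $a\in\mathbb A^N(E)$, the fiber $Y_a$ has an effective zero-cycle of
degree $d$. In particular $Y_a$ is not empty.
\end{lemma}

\begin{proof}
Let $u=(u_1,\dots,u_N)$ be indeterminates. The fiber over the $E(u)$-point $a+u$
is a base change of the generic fiber, so it has an effective zero-cycle of
degree $d$. In a projective scheme over a discrete valuation ring, the closure
of a closed point of the generic fiber is finite and flat. Hence effective
zero-cycles specialize, with the same degree. Now set $u_N,\dots,u_1$ equal to
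zero one after another.
\end{proof}

\section{An Explicit Quadratic Form}

\begin{definition}
A \emph{trivector} in $m$ variables over a field $E$ is an alternating trilinear
form $\theta$ on $E^m$. We write
$$
\theta=\sum_{|A|=3}\theta_A\,e^A ,
$$
where $A$ runs through the $3$-element subsets of $\{1,\dots,m\}$ and $e^A$ is
the wedge product of the coordinate functions indexed by $A$. A subspace is
\emph{isotropic} if the restriction of $\theta$ to it is zero. The isotropic
subspaces of dimension $d$ form a closed subscheme
$Y_d(\theta)\subseteq\Gr(d,m)$.
\end{definition}

From now on we assume that $\sqrt{-1}\in k$.

\begin{construction}\label{c:form}
Fix $m\ge3$, and let $\cA$ be the set of subsets of $\{1,\dots,m\}$ with two or
three elements. Let $K$ be the field of rational functions over $k$ in variables
$x_1,\dots,x_m$ and $y_A$, $A\in\cA$. Put
$$
x_A=\prod_{i\in A}x_i,\qquad z_A=1-y_A^2x_A,\qquad w_i=\prod_{A\ni i}z_A .
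$$
Define $c_1=1$ and $c_{i+1}=c_ix_iw_i$. Our form is
$$
q=\langle\,1,\;c_{m+1},\;c_1x_1,\;c_1w_1,\;\dots,\;c_mx_m,\;c_mw_m\,\rangle .
$$
It has dimension $2m+2$.

Extend the $2$-adic valuation of $\QQ$ to $k$, and let $k_0$ be the residue
field. Let $v$ be the Gauss extension of this valuation to $K$. Its residue field
is $\kappa=k_0(x_i,y_A)$. The entries of $q$ are units for $v$, so $q$ reduces to
a bilinear form $\bar q$ over $\kappa$. We keep the same letters for the residues
of the elements defined above.
\end{construction}

In $\kappa$ and $\Omega_\kappa$ put
$$
s_A=\frac{y_A^2x_A}{1+y_A^2x_A},\qquad \xi_i=\dlog x_i,\qquad
\xi(A)=\sum_{i\in A}\xi_i,\qquad \xi^A=\bigwedge_{i\in A}\xi_i .
$$
The $\xi_i$ are linearly independent over $\kappa$, and
\begin{equation}\label{e:dlog}
\dlog z_A=s_A\,\xi(A).
\end{equation}
Let $\kappa_0=k_0(x_i,s_A)$. Since $y_A^2\in\kappa_0$, the extension
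$\kappa/\kappa_0$ is finite and purely inseparable. In particular the $x_i$ and
$s_A$ are algebraically independent over $k_0$. For $i\ne j$ put
$$
\sigma_{ij}=\sum_{A\supseteq\{i,j\}}s_A .
$$

\begin{proposition}\label{p:compute}
We have $q\in I^3(K)$ and $\bar q\in I^3(\kappa)$. Moreover
$$
\delta(\bar q)=\sum_{|A|=3}\Theta_A\,\xi^A ,
$$
where the $\Theta_A$ lie in the polynomial ring $\FF_2[s_B:B\in\cA]$ and satisfy
$$
\Theta_A\equiv s_A^2+s_A
$$
modulo the ideal generated by the $\sigma_{ij}$.
\end{proposition}

\begin{proof}
The first part of the computation is valid in both $W(K)$ and $W(\kappa)$. In
these rings $2=0$, so $\langle a\rangle=1+[a]$, and
\begin{equation}\label{e:rules}
[ab]=[a]+[b]+[a][b],\qquad [ab^2]=[a],\qquad [a][1-a]=0 .
\end{equation}
We have $\langle c_i\rangle[x_i][w_i]=\langle c_i,c_ix_i,c_iw_i,c_{i+1}\rangle$.
Summing over $i$, the entries $c_2,\dots,c_m$ cancel in pairs. Hence
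$$
q=\sum_i[x_i][w_i]+\sum_i[c_i][x_i][w_i].
$$
By \eqref{e:rules} we have, modulo $I^4$,
\begin{align*}
[x_i][w_i]&\equiv\sum_{A\ni i}[x_i][z_A]
 +\sum_{\{A,B\}:\ i\in A\cap B}[x_i][z_A][z_B],\\
0=[x_A][z_A]&\equiv\sum_{i\in A}[x_i][z_A]
 +\sum_{\{i,j\}\subseteq A}[x_i][x_j][z_A].
\end{align*}
Here braces denote unordered pairs of distinct elements. Sum the first
congruence over $i$ and the second over $A$, and add. The terms $[x_i][z_A]$
cancel, and we obtain, modulo $I^4$,
\begin{equation}\label{e:three}
\begin{split}
q\equiv{}&\sum_A\ \sum_{\{i,j\}\subseteq A}[x_i][x_j][z_A]\\
&+\sum_i\ \sum_{\{A,B\}:\ i\in A\cap B}[x_i][z_A][z_B]
 +\sum_i[c_i][x_i][w_i].
\end{split}
\end{equation}
Thus $q$ and $\bar q$ lie in $I^3$.

We now apply $\delta$ to the three sums in \eqref{e:three}, over $\kappa$. By
\eqref{e:dlog}, every logarithmic differential that occurs is a combination of
the $\xi_i$ with coefficients in $\FF_2[s_B]$. So the $\Theta_A$ are
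polynomials.

In the first sum, the term $s_A\,\xi_i\wedge\xi_j\wedge\xi(A)$ is zero if
$|A|=2$ and equals $s_A\xi^A$ if $|A|=3$. In the second case there are three
pairs $\{i,j\}$. So the first sum contributes $s_A$ to $\Theta_A$.

The $i$-th term of the second sum gives
$$
\xi_i\wedge\sum_{\{A,B\}:\ i\in A\cap B}s_As_B\,\xi(A)\wedge\xi(B).
$$
Let $i,j,l$ be distinct. The coefficient of $\xi_i\wedge\xi_j\wedge\xi_l$ in this
expression is the sum of $s_As_B$ over the ordered pairs $(A,B)$ with $A\ne B$,
$A\supseteq\{i,j\}$ and $B\supseteq\{i,l\}$. The only member of $\cA$ containing
both $\{i,j\}$ and $\{i,l\}$ is $\{i,j,l\}$. So this coefficient is
$$
\sigma_{ij}\sigma_{il}+s_{\{i,j,l\}}^2 .
$$
A given $3$-element set $A$ arises from three choices of $i$. So the second sum
contributes $s_A^2$ to $\Theta_A$, modulo the $\sigma_{ij}$.

Finally
$\xi_i\wedge\dlog w_i=\sum_{j\ne i}\sigma_{ij}\,\xi_i\wedge\xi_j$. So the third
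sum contributes zero modulo the $\sigma_{ij}$.
\end{proof}

We regard $\Theta=\sum\Theta_Ae^A$ as a family of trivectors over the affine
space with coordinates $s_A$.

\begin{corollary}\label{c:realize}
Let $\theta$ be a trivector in $m$ variables over a field $E$ of characteristic
two. There are an extension $E_1/E$ of $2$-power degree and a point
$a\in E_1^{\cA}$ such that $\Theta(a)=\theta$.
\end{corollary}

\begin{proof}
For $|A|=3$ choose $a_A$ with $a_A^2+a_A=\theta_A$. These elements lie in a tower
of quadratic extensions of $E$. Let $a_{\{i,j\}}$ be the sum of the $a_A$ over
the $3$-element sets $A$ containing $i$ and $j$. Then every $\sigma_{ij}$
vanishes at $a$, and Proposition \ref{p:compute} applies.
\end{proof}

\section{Trivectors in Nine Variables}

In this section $m=9$ and all fields have characteristic two. We produce the two
trivectors to which $\Theta$ will be specialized.

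\begin{lemma}\label{l:six}
Over an algebraically closed field there is a trivector $\theta$ with
$Y_6(\theta)=\emptyset$.
\end{lemma}

\begin{proof}
The space of trivectors has dimension $84$. Those vanishing on a given
$6$-dimensional subspace form a linear subspace of codimension $\binom63=20$.
Since $\dim\Gr(6,9)=18$, the trivectors with $Y_6(\theta)\ne\emptyset$ lie in a
subvariety of dimension at most $82$.
\end{proof}

For the second trivector we identify $\{1,\dots,9\}$ with the affine plane
$\FF_3^2$. The following fact is classical.

\begin{lemma}\label{l:cap}
Every set of five points of $\FF_3^2$ contains a line.
\end{lemma}

\begin{proof}
Suppose that $B$ has five points and contains no line. For each of the four
directions, the three parallel lines in that direction meet $B$ in $2$, $2$ and
$1$ points. So each direction is spanned by exactly two pairs of points of $B$.
This accounts for $8$ pairs, but $B$ has $10$.
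\end{proof}

\begin{construction}
Choose a lift $b_i\in\ZZ^2$ of each point $i\in\FF_3^2$. The three points of a
line $\ell$ add up to zero, so
$b_\ell=\frac13\sum_{i\in\ell}b_i$ lies in $\ZZ^2$. For
$t=(t_1,t_2)\in(E^\times)^2$ and $b=(b',b'')\in\ZZ^2$ write
$t^b=t_1^{b'}t_2^{b''}$. Put
$$
\theta_t=\sum_\ell t^{b_\ell}\,e^\ell ,
$$
where $\ell$ runs through the twelve lines.
\end{construction}

Trivectors supported on these twelve lines occur in the classification of
Vinberg and Elashvili \cite{VE78}. The next proof is a valuation theoretic form
of the fixed point method of Reichstein and Youssin \cite{RY01}.

\begin{proposition}\label{p:five}
Let $\nu$ be a valuation of a field $E$ and let $t\in(E^\times)^2$. If $\theta_t$
has an isotropic subspace of dimension $5$ over $E$, then
$\nu(t^b)\in3\,\nu(E^\times)$ for some $b\in\ZZ^2\setminus3\ZZ^2$.
\end{proposition}

\begin{proof}
Put $\gamma_i=\frac13\nu(t^{b_i})\in\nu(E^\times)\otimes\QQ$, so that
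$\nu(t^{b_\ell})=\sum_{i\in\ell}\gamma_i$. Suppose that the conclusion fails.
Then
\begin{equation}\label{e:distinct}
\gamma_i-\gamma_j\notin\nu(E^\times)\qquad\text{for }i\ne j .
\end{equation}

Let $N\subset E^9$ be any subspace of dimension $5$, with Pl\"ucker coordinates
$p_B$. Choose a $5$-element set $B$ for which
$\nu(p_B)+\sum_{i\in B}\gamma_i$ is minimal. There is a basis $(u_i)_{i\in B}$ of
$N$ whose coordinates satisfy $u_{i,i}=1$ and $u_{i,j}=0$ for
$j\in B\setminus\{i\}$. For $j\notin B$ we have $u_{i,j}=p_{B'}/p_B$, where $B'$
is obtained from $B$ by replacing $i$ with $j$. The choice of $B$ gives
$\nu(u_{i,j})+\gamma_j\ge\gamma_i$, and \eqref{e:distinct} excludes equality.
Hence
\begin{equation}\label{e:strict}
\nu(u_{i,j})+\gamma_j>\gamma_i\qquad\text{for all }i\in B\text{ and }j\ne i .
\end{equation}

By Lemma \ref{l:cap}, $B$ contains a line $\{i_1,i_2,i_3\}$. We have
$$
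\theta_t(u_{i_1},u_{i_2},u_{i_3})
=\sum t^{b_\ell}\,u_{i_1,j_1}u_{i_2,j_2}u_{i_3,j_3},
$$
where the sum is over the ordered triples $(j_1,j_2,j_3)$ that form a line
$\ell$. The term indexed by $(i_1,i_2,i_3)$ has valuation
$\gamma_{i_1}+\gamma_{i_2}+\gamma_{i_3}$. By \eqref{e:strict}, every other term
has strictly larger valuation. So the sum is not zero, and $N$ is not isotropic.
\end{proof}

\begin{corollary}\label{c:three}
Let $t^{(1)},\dots,t^{(a)}$ be $a$ pairs of independent variables, and let $E$ be
the field of iterated Laurent series over $k_0$ in these $2a$ variables. Every
closed point of
$$
Y_5(\theta_{t^{(1)}})\times_E\cdots\times_EY_5(\theta_{t^{(a)}})
$$
has degree divisible by $3^a$.
\end{corollary}

\begin{proof}
The field $E$ is henselian, with value group $\Gamma=(\ZZ^2)^a$. Let $E'$ be the
residue field of a closed point, and let $\Gamma'\subset\Gamma\otimes\QQ$ be its
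value group. By Proposition \ref{p:five}, $\Gamma'/\Gamma$ contains a nonzero
element of each of the $a$ summands $\frac13\ZZ^2/\ZZ^2$ of
$\frac13\Gamma/\Gamma$. So $3^a$ divides $[\Gamma':\Gamma]$, which divides
$[E':E]$ by (V1).
\end{proof}

\section{Degrees of Splitting Fields}

Fix $r\ge1$. We carry out Construction \ref{c:form} with $m=9$ on $r$ disjoint
sets of variables. From now on $K$ denotes the field of rational functions over
$k$ in all of these variables, $v$ its Gauss valuation, and $\kappa$ the residue
field. We obtain forms $q_1,\dots,q_r\in I^3(K)$ of dimension $20$. Let
$s^{(\rho)}$ denote the elements $s_A$ belonging to $q_\rho$. Let
$\kappa_0\subset\kappa$ be the rational function field over $k_0$ generated by
all the $x_i$ and $s_A$. As before, $[\kappa:\kappa_0]$ is a power of $2$.

\begin{proposition}\label{p:residue}
Let $L/K$ be a finite extension over which $q_1,\dots,q_r$ are all hyperbolic.
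Let $\lambda$ be the residue field of any extension of $v$ to $L$. Then
$[\lambda:\kappa]$ is divisible by $32^{r-a}\,48^a$ for some $a$ with
$0\le a\le r$.
\end{proposition}

\begin{proof}
Let $V_\rho\subset\Omega_\kappa\otimes\lambda$ be the span of the nine forms
$\xi_i$ belonging to $q_\rho$. The sum of the $V_\rho$ is direct. Let $U_\rho$ be
the kernel of $V_\rho\to\Omega_\lambda$, and put $j_\rho=\dim U_\rho$. By Lemma
\ref{l:kernel},
\begin{equation}\label{e:two}
2^{j_1+\cdots+j_r}\ \text{ divides }\ [\lambda:\kappa].
\end{equation}

By Lemma \ref{l:reduce}, $\bar q_\rho$ is zero in $W(\lambda)$. So
$\delta(\bar q_\rho)\in\wedge^3V_\rho$ maps to zero in $\Omega^3_\lambda$. The
map $\wedge^3(V_\rho/U_\rho)\to\Omega_\lambda^3$ is injective, so
$\delta(\bar q_\rho)$ maps to zero in $\wedge^3(V_\rho/U_\rho)$. Use the basis
$\xi_i$ to identify $V_\rho^*$ with $\lambda^9$. By Proposition \ref{p:compute},
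$\delta(\bar q_\rho)$ becomes the trivector $\Theta(s^{(\rho)})$, and we have
shown that the annihilator of $U_\rho$ is isotropic for it. Thus the
$\kappa_0$-scheme
$$
Y_{9-j_\rho}\bigl(\Theta(s^{(\rho)})\bigr)
$$
has a $\lambda$-point. This scheme is the generic fiber of a projective family
over the affine space with function field $\kappa_0$.

Suppose that $j_\rho\le3$. Then $Y_6(\Theta(s^{(\rho)}))$ has a $\lambda$-point.
By Lemma \ref{l:special} and Corollary \ref{c:realize}, $Y_6(\theta)$ is then
nonempty for every trivector $\theta$ over the algebraic closure of $k_0$. This
contradicts Lemma \ref{l:six}. So $j_\rho\ge4$ for all $\rho$.

Number the forms so that $j_\rho=4$ for $\rho\le a$ and $j_\rho\ge5$ for
$\rho>a$. By \eqref{e:two}, $[\lambda:\kappa]$ is divisible by
$16^a\,32^{r-a}$. It remains to show that it is divisible by $3^a$.

Let $E$ be the field of Corollary \ref{c:three}, and let $Y$ be the product
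considered there. By Corollary \ref{c:realize}, there is an extension $E_1/E$ of
$2$-power degree over which each $\theta_{t^{(\rho)}}$ is a value of $\Theta$.
Hence $Y_{E_1}$ is a fiber of the family whose generic fiber is
$$
\prod_{\rho\le a}Y_5\bigl(\Theta(s^{(\rho)})\bigr).
$$
This generic fiber has a $\lambda$-point. By Lemma \ref{l:special}, $Y_{E_1}$ has
a zero-cycle of degree $[\lambda:\kappa_0]$. Its push-forward to $Y$ has degree
$$
[E_1:E]\,[\kappa:\kappa_0]\,[\lambda:\kappa].
$$
By Corollary \ref{c:three} this number is divisible by $3^a$. The first two
factors are powers of $2$, so $3^a$ divides $[\lambda:\kappa]$.
\end{proof}

\begin{theorem}\label{t:lower}
If $q_1,\dots,q_r$ are all hyperbolic over a finite extension $L$ of $K$, then
$[L:K]$ is divisible by $16^r$ and is at least $32^r$.
\end{theorem}

\begin{proof}
By (V1), (V2) and Proposition \ref{p:residue}, $[L:K]$ is a nonempty sum of
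positive multiples of numbers $32^{r-a}48^a$. Each such number is divisible by
$16^r$ and is at least $32^r$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:powers}]
Write $n=2l+1$ or $2l+2$. For $l\le8$, the bound of Proposition \ref{p:upper} is
the number $t(\Spin_n)$ in Theorem \ref{t:torsion}. Together with Lemma
\ref{l:forms}, this proves Theorem \ref{t:main}(i).

Let $l=9$ and $G=(\Spin_n)^r$. A $G$-torsor is a product of $r$ torsors under
$\Spin_n$. Splitting them one after another by Proposition \ref{p:upper}, we
obtain a splitting field of degree dividing $32^r$. By Theorem \ref{t:torsion}
each factor has a zero-cycle of degree $16$, so the index divides $16^r$.

For the example, replace $k$ by $k(\sqrt{-1})$. Each $q_\rho$ represents $1$, and
hence $-1$. By Lemma \ref{l:forms} it comes from a $\Spin_n$-torsor $T_\rho$ over
$K$. Let $T=T_1\times\cdots\times T_r$. Theorem \ref{t:lower} shows that $16^r$
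divides $\ind(T)$ and that $\sd(T)\ge32^r$. So $\ind(T)=16^r$ and
$\sd(T)=32^r$. This proves Theorem \ref{t:powers}, and the case $r=1$ is Theorem
\ref{t:main}(ii).
\end{proof}

\end{document}
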